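\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\mathrm{mod}\,\,#1)}
\DeclareMathOperator{\hgt}{ht}
\def\calA{{\mathcal A}}\def\calZ{{\mathcal Z}}
\def\dbE{{\mathbb E}}\def\dbH{{\mathbb H}}\def\dbN{{\mathbb N}}
\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\grC{{\mathfrak C}}\def\grM{{\mathfrak M}}
\def\grP{{\mathfrak P}}\def\grS{{\mathfrak S}}
\def\gra{{\mathfrak a}}\def\grc{{\mathfrak c}}
\def\grq{{\mathfrak q}}\def\grs{{\mathfrak s}}
\def\alp{{\alpha}}\def\bet{{\beta}}\def\gam{{\gamma}}\def\Gam{{\Gamma}}
\def\del{{\delta}}\def\kap{{\kappa}}\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Two squares, two cubes and two sixth powers]{On sums of two squares, two cubes and two sixth powers: exceptional sets and prime variables}
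\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P32, 11P55, 11F72}
\keywords{Waring's problem, Hardy-Littlewood method, spectral theory}
\begin{abstract} Let $\psi$ increase to infinity no faster than a small power. We show that the expected asymptotic formula for sums of two squares, two positive cubes and two sixth powers holds, with relative error $O(1/\psi(n))$, for all but $O(\psi(X)^2(\log X)^{-0.517})$ of the integers $n$ with $X/2<n\le X$. We show also that every large integer is the sum of two squares, two cubes of primes and two sixth powers of primes.\end{abstract}
\maketitle

\section{Introduction} In the equation
\begin{equation}\label{1.1}
x_1^2+x_2^2+x_3^3+x_4^3+x_5^6+x_6^6=n,
\end{equation}
the reciprocals of the exponents add up to exactly $2$. Even square-root cancellation in each of the associated exponential sums would give a minor arc bound only as small as the expected main term, so the problem lies on the convexity barrier of the circle method. We gain a power of a logarithm over this barrier, uniformly in the accuracy demanded of the asymptotic formula. When one asks only for a lower bound, the gain is large enough that four of the six variables may be taken prime.\par

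Write $R(n)$ for the number of solutions of (\ref{1.1}) in natural numbers. With $e(z)=e^{2\pi iz}$ and $S_k(q,a)=\sum_{r=1}^qe(ar^k/q)$, put
$$\grS(n)=\sum_{q=1}^\infty \sum_{\substack{a=1\\ (a,q)=1}}^q q^{-6}S_2(q,a)^2S_3(q,a)^2S_6(q,a)^2e(-na/q)$$
and
$$\grC=\Gam(\tfrac32)^2\Gam(\tfrac43)^2\Gam(\tfrac76)^2=\tfrac{27}{32}\sqrt[3]{2}\,\Gam(\tfrac43)^6.$$
One has $1\ll \grS(n)\ll 1$ (see \cite[\S2]{Woo2014}). Following Wooley \cite{Woo2014}, we call $\psi(t)$ {\it sedately increasing} if it increases monotonically to infinity and is $O(t^\lambda)$ for a sufficiently small fixed $\lambda>0$. Let $E(X;\psi)$ count the natural numbers $n\le X$ for which
\begin{equation}\label{1.2}
|R(n)-\grC\grS(n)n|>n\psi(n)^{-1}.
\end{equation}
Wooley \cite[Theorem 1.1]{Woo2014} proved that $E(X;\psi)\ll \psi(X)^2(\log X)^3$. Thus the asymptotic formula has $O((\log X)^{3+\eps})$ exceptions up to $X$, a number that L\"u and Mu \cite{LM2015} reduced to $O((\log X)^{2+\eps})$. Our first result involves the constant
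$$\kap=\tfrac94-\sqrt3=0.5179\ldots .$$

\begin{theorem}\label{theorem1.1}
Let $\psi(t)$ be sedately increasing. Then
\begin{equation}\label{1.3}
E(X;\psi)-E(X/2;\psi)\ll \psi(X)^2(\log X)^{\eps-\kap}.
\end{equation}
Moreover, one has
\begin{equation}\label{1.4}
E(X;\psi)\ll \min\left\{ \psi(X)^2(\log X)^{1-\kap+\eps},\ \psi(X)^{2/\kap+\eps}\right\}.
\end{equation}
\end{theorem}

Hence the exponent $3$ in Wooley's theorem may be replaced by $0.483$ for every sedately increasing $\psi$, and one also has the bound $E(X;\psi)\ll \psi(X)^4$, free of logarithms. When $\psi(t)=(\log t)^{0.258}$, the right hand side of (\ref{1.3}) tends to zero. For all large $n$, therefore,
$$R(n)=\grC\grS(n)n+O\left(n(\log n)^{-0.258}\right).$$

\begin{theorem}\label{theorem1.2}
Every sufficiently large integer $n$ can be written in the form
$$n=u^2+v^2+p_1^3+p_2^3+p_3^6+p_4^6,$$
with $u,v\in \dbN$ and $p_1,\ldots ,p_4$ prime. The number of such representations is at least $n\exp(-11(\log \log n)^2)$.
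\end{theorem}

For comparison, Wooley \cite{Woo2013} used Golubeva's method to solve (\ref{1.1}) in unrestricted natural numbers, for all large $n$, on the Generalised Riemann Hypothesis. The related problem of two squares and three cubes also lies on the convexity barrier, and there the asymptotic formula is due to Hooley \cite{Hoo1981}.\par

As in \cite{Woo2014}, we work with an exponential sum over the exceptional set. The minor arc contribution takes the form $\sum_m a(m)B(m)$, where $a(m)$ counts representations of $m$ as a sum of two cubes, and Cauchy's inequality returns the convexity bound. However, sums of two cubes are unevenly distributed modulo the primes $p\equiv 1\mmod{3}$, whereas $|B(m)|^2$ does not concentrate on the classes that they favour. The latter fact is proved in \S3, by treating a shifted convolution spectrally (compare Blomer and Harcos \cite{BH2008}). We may therefore insert a periodic weight into Cauchy's inequality. The weight, built in \S4, is the square root of a product of local densities, as in Kakutani's theorem on product measures \cite{Kak1948}. It is truncated in the manner of Radziwi\l\l\ and Soundararajan \cite{RS2015}. To avoid losing a logarithm in summing over arcs of different heights, we adapt a scaling argument of Liu and Zhao \cite{LZ2021} and of Br\"udern and Wooley \cite[Lemma 2.3]{BW2023}. For Theorem \ref{theorem1.2} we retain a single popular residue class, to a modulus with many prime factors. Such classes were used by Erd\H os \cite{Erd1936} to find integers with many representations as sums of powers.\par

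One expects that $E(X;\psi)=O(1)$ for every sedately increasing $\psi$, which amounts to a power saving in the asymptotic formula for every $n$. This we do not prove.\par

Statements involving $\eps$ are asserted for every $\eps>0$. Implicit constants may depend on $\eps$ and $\psi$, and the letter $p$ always denotes a prime.

\section{Opening manoeuvres} Let $X$ be large, and put $L=\log X$, $\del=10^{-6}$,
$$P=X^{1/3},\quad Y=X^{1/6},\quad W=X^{1/100}\quad \text{and}\quad H^*=X^{1/3-2\del}.$$
We identify $[0,1)$ with $\dbR/\dbZ$ and write $z_\alp=\alp+i/X$. With $\vartheta(z)=\sum_{u\in \dbZ}e(u^2z)$, our generating functions are
$$\Theta(\alp)=\vartheta(z_\alp)^2\quad \text{and}\quad f_k(\alp)=\sum_{1\le x\le X^{1/k}}e(x^kz_\alp)\quad (k=3,6).$$
Suppose that $n\le X$. A divisor estimate for the two cubes shows that (\ref{1.1}) has $O(X^{5/6+\eps})$ integral solutions with $x_1x_2=0$ and $x_3,\ldots ,x_6\ge 1$. By orthogonality, therefore,
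\begin{equation}\label{2.1}
\int_0^1\Theta(\alp)f_3(\alp)^2f_6(\alp)^2e(-nz_\alp)\d\alp =4R(n)+O(X^{5/6+\eps}).
\end{equation}

\par For $z$ in the upper half-plane $\dbH$, let $\hgt(z)$ be the maximum of $\mathrm{Im}\,\gam z$ over $\gam\in \mathrm{SL}_2(\dbZ)$. Then $\hgt(z)\ge \sqrt3/2$, and
$$\hgt(z_\alp)=X\Upsilon(\alp)^{-2},\quad \text{where}\quad \Upsilon(\alp)=\min_{\substack{q\ge 1\\ (a,q)=1}}\left( q^2+X^2(q\alp-a)^2\right)^{1/2}.$$
When $\hgt(z_\alp)>1$ the minimising fraction $a/q$ is unique, and we call its denominator $q(\alp)$. Let $\grM(Q)$ be the set of $\alp\in [0,1)$ with $\Upsilon(\alp)\le Q$. On this set one has $q\le Q$ and $|q\alp-a|\le Q/X$, so its measure is $O(Q^2/X)$.\par

The function $\vartheta^2$ is a modular form of weight one for $\Gam_1(4)$. Its transforms $\vartheta^2|\gam$ by the elements of $\mathrm{SL}_2(\dbZ)$ form a finite set of power series in $e(z/4)$. Hence $(\mathrm{Im}\,z)^{1/2}\vartheta(z)^2\ll \hgt(z)^{1/2}$, and in particular
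\begin{equation}\label{2.2}
\Theta(\alp)\ll X\Upsilon(\alp)^{-1}.
\end{equation}
Suppose that $\alp=a/q+\bet$ with $(a,q)=1$, and write $w=\bet+i/X$. Poisson summation gives
$$\vartheta(z_\alp)=q^{-1}(-2iw)^{-1/2}\sum_{h\in \dbZ}e\Bigl( \frac{-h^2}{4q^2w}\Bigr) \sum_{r=1}^qe\Bigl( \frac{ar^2+hr}{q}\Bigr) .$$
When $q^2X|w|^2\le L^{-2}$, the first exponential here is $O(e^{-h^2L^2})$, and so
\begin{equation}\label{2.3}
\Theta(\alp)=q^{-2}S_2(q,a)^2(-2iw)^{-1}+O(1).
\end{equation}
The number $q^{-1}S_2(q,a)^2$ is $(-1)^{(q-1)/2}$ when $q$ is odd, is $0$ when $q\equiv 2\mmod{4}$, and is $e(a/4)-e(-a/4)$ when $4|q$. The usual bound for Ramanujan sums thus yields
\begin{equation}\label{2.4}
\gra_q(m):=\sum_{\substack{a=1\\ (a,q)=1}}^qq^{-2}S_2(q,a)^2e(-am/q)\ll (q,m)/q.
\end{equation}

\par Let $\grP$ be the union of the arcs $|\alp-a/q|\le W/X$ with $q\le W$ and $(a,q)=1$. On these arcs (\ref{2.3}) is valid, and partial summation gives
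$$f_k(\alp)=q^{-1}S_k(q,a)v_k(\bet)+O(W^2),\quad v_k(\bet)=\int_0^{X^{1/k}}e(\gam^kw)\d\gam\ll |w|^{-1/k}.$$
These two approximations alter the contribution of $\grP$ to (\ref{2.1}) by $O(W^5X^{5/6})$. The terms of $\grS(n)$ with $q>W$ sum to $O(W^{-1/2})$, as is shown in \cite[\S2]{Woo2014}, and the singular integral may be completed with error $O(X/W)$. By Fourier inversion, the integral
$$\int_{-\infty}^\infty (-2iw)^{-1}v_3(\bet)^2v_6(\bet)^2e(-nw)\d\bet$$
is $\pi$ times the volume of the region $\gam_1^3+\gam_2^3+\gam_3^6+\gam_4^6\le n$, $\gam_i\ge 0$, and so equals $4\grC n$. Hence
\begin{equation}\label{2.5}
\int_\grP \Theta(\alp)f_3(\alp)^2f_6(\alp)^2e(-nz_\alp)\d\alp =4\grC\grS(n)n+O(X^{1-\del}).
\end{equation}
When $\alp\notin \grP$, Dirichlet's theorem supplies coprime $a$ and $q$ with
\begin{equation}\label{2.6}
W<q\le X/W\quad \text{and}\quad |\alp-a/q|\le q^{-2}.
\end{equation}
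Weyl's inequality \cite[Lemma 2.4]{Vau1997} and partial summation then show that
\begin{equation}\label{2.7}
f_6(\alp)\ll Y^{1+\eps}W^{-1/32}\ll YX^{-\del}\quad (\alp\notin \grP).
\end{equation}

\par Fix a smooth function $\eta:[0,\infty)\rightarrow [0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $H\ge 2$, define
$$\Theta_H(\alp)=\Theta(\alp)\eta(\hgt(z_\alp)/H).$$
The next lemma removes the arcs lying between $\grP$ and the support of $\Theta_{H^*}$. Its proof is a simple form of Br\"udern's pruning argument \cite[Lemma 2]{Bru1988}.

\begin{lemma}\label{lemma2.1}
Let $F$ be the mean of finitely many products $h_1h_2$, each factor having the form $\sum_{1\le x\le P}c(x)e(\alp x^3)$ with $|c(x)|\le 1$. Let $Z\ge 1$, and let $G$ be a trigonometric polynomial with $G(\alp)\ll ZY^2X^{-2\del}$ for $\alp\notin \grP$. Then
$$\int_0^1\Theta FG\d\alp =\int_\grP \Theta FG\d\alp +\int_0^1\Theta_{H^*}FG\d\alp +O(ZX^{1-\del}).$$
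\end{lemma}

\begin{proof} The function $\Theta-\Theta_{H^*}$ equals $\Theta$ on $\grP$, is bounded by $|\Theta|$, and vanishes outside $\grM(PX^\del)$. The sum
$$\sum_{a=1}^q\int_{|q\alp-a|\le Q/X}e(l\alp)\d\alp$$
is zero unless $q|l$, and never exceeds $2Q/X$ in modulus. On summing over $q\le Q$, and using a divisor estimate when $l\ne 0$, we obtain
$$\int_{\grM(Q)}|h_i(\alp)|^2\d\alp \ll Q^2X^{-1}P+QX^{\eps-1}P^2.$$
By (\ref{2.2}), the integral of $|\Theta F|$ over $\grM(Q)\setminus \grM(Q/2)$ is therefore $O(QP+X^\eps P^2)$. Its integral over $\grM(PX^\del)$ is then $O(P^2X^\del)$, and the lemma follows because $P^2Y^2=X$.
\end{proof}

We shall need two paucity estimates for the equation
\begin{equation}\label{2.8}
x_1^k+x_2^k-x_3^k-x_4^k=h\quad (1\le x_i\le T).
\end{equation}
When $h=0$ and $k\in \{3,6\}$, it has $O(T^{11/6+\eps})$ solutions with $\{x_1,x_2\}\ne \{x_3,x_4\}$, by Skinner and Wooley \cite[Theorem 1.2]{SW1995}. When $h\ne 0$ and $k=6$, it has $O(T^{1+2/\sqrt6+\eps})$ solutions, uniformly in $h$. This is deduced from Marmon \cite[Theorem 1.4]{Mar2011} in \cite[\S3.3]{CKMS2023}. Both bounds are $O(T^{15/8})$.

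\section{A variance estimate} We begin with a bound for the Fourier coefficients of a smooth automorphic function. Any polynomial dependence on the level will suffice. Let $\Delta=y^2(\partial_x^2+\partial_y^2)$.

\begin{lemma}\label{lemma3.1}
Let $N\ge 4$ and $H\ge 2$. Suppose that $\Phi$ is a smooth $\Gam_1(N)$-invariant function on $\dbH$ which vanishes when $\hgt(z)>2H$, and that $\Delta^k\Phi(z)\ll_k N\hgt(z)$ for each $k\ge 0$. Then, for $y>0$ and every integer $h\ne 0$,
$$\int_0^1\Phi(x+iy)e(-hx)\d x\ll N^{O(1)}\left( y^{3/8}+H^{1/2}y^{1/2-\eps}\right) \quad (0<\eps\le \tfrac18),$$
the exponent of $N$ being absolute.
\end{lemma}

\begin{proof} The surface $\Gam_1(N)\backslash \dbH$ has area $O(N^2)$, and it has $O(N^2)$ cusps, each of width at most $N$. By the spectral theorem \cite[Theorem 7.3]{Iwa2002}, the function $\Phi$ differs by a constant from
\begin{equation}\label{3.1}
\sum_j\langle \Phi,u_j\rangle u_j(z)+\frac{1}{4\pi}\sum_\grc \int_{-\infty}^\infty \langle \Phi,E_\grc(\cdot,\tfrac12+it)\rangle E_\grc(z,\tfrac12+it)\d t.
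\end{equation}
Here the $u_j$ form an orthonormal basis of cusp forms, with $-\Delta u_j=(\frac14+t_j^2)u_j$, and $E_\grc$ is the Eisenstein series at the cusp $\grc$. The constant plays no part, as $h\ne 0$. Write the $h$th Fourier coefficient of $u_j$ as $\rho_j(h)y^{1/2}K_{it_j}(2\pi|h|y)$. By Kim and Sarnak \cite[Appendix 2]{Kim2003}, either $t_j$ is real or $|t_j|\le 7/64$. On applying Stirling's formula in
$$K_{it}(x)=\frac{1}{8\pi i}\int_{(\sigma)}\Gam\Bigl( \frac{s+it}{2}\Bigr) \Gam\Bigl( \frac{s-it}{2}\Bigr) (x/2)^{-s}\d s,$$
one finds that
\begin{equation}\label{3.2}
K_{it}(x)\ll_\sigma (1+|t|)e^{-\pi|t|/2}x^{-\sigma}\quad (x>0).
\end{equation}
This holds for $t=t_j$ with $\sigma=\frac18$, and for real $t$ with $0<\sigma\le \frac18$.\par

We treat the cusp forms first. Choose the basis so that each $u_j$ is a linear combination of functions $u(lz)$ with $l|N$, where $u$ is a single newform. Then $\sum_{h\ge 1}\rho_j(\pm h)h^{-s}$ is the product of $L(s,u)$ and a Dirichlet polynomial supported on the divisors of $N$. The Euler factors of $L(s,u)$ have degree at most two. Their inverse roots have modulus at most $p^{7/64}$ by \cite[Appendix 2]{Kim2003}, and at most $1$ at ramified primes. Multiplying by $L(s,u)^{-1}$, we can bound the coefficients of the Dirichlet polynomial in terms of the $\rho_j(\pm l)$ with $l|N$. It follows that
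$$\rho_j(h)\ll N^{O(1)}|h|^{1/8}\max_{1\le |l|\le N}|\rho_j(l)|.$$
The spectral large sieve \cite[Proposition 4.7]{Dra2017}, applied for each even character modulo $N$, shows that for $T\ge 1$ and $1\le |l|\le N$ one has
$$\sum_{|t_j|\le T}e^{-\pi|t_j|}|\rho_j(l)|^2\ll (NT)^{O(1)}.$$
In view of (\ref{3.2}), therefore,
\begin{equation}\label{3.3}
\sum_{|t_j|\le T}|\rho_j(h)y^{1/2}K_{it_j}(2\pi|h|y)|^2\ll (NT)^{O(1)}y^{3/4}.
\end{equation}

\par Now let $u$ be any linear combination, of norm $1$, of the $u_j$ with $|t_j|\le 2T$. The part of the surface on which $\hgt>1$ is a disjoint union of cylinders of width at most $N$. On each of them $\hgt=y$, and $u$ has mean zero in $x$. Wirtinger's inequality thus gives
$$\|\hgt\cdot u\|^2\ll 1+N^2\langle -\Delta u,u\rangle \ll N^2T^2.$$
Hence $\langle (1-\Delta)^k\Phi,u\rangle \ll_k N^3T$, by Cauchy's inequality, and by duality
$$\sum_{T\le 1+|t_j|<2T}|\langle \Phi,u_j\rangle|^2\ll_k N^6T^{2-4k}.$$
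We take $k$ large, combine this with (\ref{3.3}), and sum over dyadic $T$. The cusp forms are then seen to contribute $O(N^{O(1)}y^{3/8})$.\par

Apart from a factor that is bounded when $\mathrm{Re}\,s=\frac12$, the series $E_\grc(z,s)$ is the sum of $y^s|cz+d|^{-2s}$ over the coprime pairs $(c,d)$ in certain classes modulo $N$. M\"obius inversion expresses it as a combination, with bounded coefficients, of $N^{O(1)}$ series
$$L(2s,\chi)^{-1}\sum_{(c,d)\equiv (c_0,d_0)\mmod{N}}y^s|cz+d|^{-2s},$$
where $\chi$ is a character modulo $N$. Apply Poisson summation in $d$, and continue to $s=\frac12+it$. The coefficient of $e(hx)$ in the inner sum is then $2\pi^s\Gam(s)^{-1}y^{1/2}K_{it}(2\pi|h|y)$ times a sum of bounded terms indexed by the divisors of $Nh$. By (\ref{3.2}) with $\sigma=\eps$, and the classical bound $L(1+2it,\chi)^{-1}\ll (N(1+|t|))^{O(1)}$, the $h$th Fourier coefficient of $E_\grc(z,\frac12+it)$ is
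$$\ll (N(1+|t|))^{O(1)}y^{1/2-\eps}.$$
On the other hand, Bessel's inequality gives
$$\sum_\grc \int_{-\infty}^\infty (1+|t|)^{4k}|\langle \Phi,E_\grc(\cdot,\tfrac12+it)\rangle|^2\d t\ll_k \|(1-\Delta)^k\Phi\|^2\ll_k N^4H.$$
By Cauchy's inequality, the second term in (\ref{3.1}) contributes $O(N^{O(1)}H^{1/2}y^{1/2-\eps})$. This proves the lemma.
\end{proof}

In the rest of this section we suppose that $L^2\le H\le H^*$, and write
$$\Theta_H(\alp)=\sum_{l\in \dbZ}\rho(l)e(l\alp).$$

\begin{lemma}\label{lemma3.2}
One has $\rho(l)\ll X^\eps$ for $1\le l\le X$, and
\begin{equation}\label{3.4}
\sum_l|\rho(l)|^2\ll X\log H,\qquad \sum_{|l|>X^2/2}|\rho(l)|^2\ll 1.
\end{equation}
Also, there is an absolute constant $c>0$ such that, for $b\in \dbZ$, $r\in \dbN$ and $h\ne 0$,
\begin{equation}\label{3.5}
\sum_l\rho(l)\overline{\rho(l+h)}e(lb/r)\ll r^cX^{2/3-\del+\eps}.
\end{equation}
\end{lemma}

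\begin{proof} Since $H\ge L^2$, the formula (\ref{2.3}) holds on the support of $\Theta-\Theta_H$. There one has $\hgt(z_\alp)=(q^2X|w|^2)^{-1}$, which does not depend on $a$. We may therefore sum over $a$ first. By (\ref{2.4}), when $1\le l\le X$ the $l$th Fourier coefficient of $\Theta-\Theta_H$ is
$$\ll 1+L\sum_{q\le X}(q,l)/q\ll X^\eps.$$
That of $\Theta$ is also $O(X^\eps)$, and the first assertion follows. On the support of $\Theta_H$ one has $(X/(2H))^{1/2}\le \Upsilon(\alp)\le 2X^{1/2}$. By (\ref{2.2}), each dyadic range of $\Upsilon$ contributes $O(X)$ to $\int_0^1|\Theta_H|^2\d\alp$, and this gives the first bound in (\ref{3.4}).\par

Let $j(g,z)$ be the usual factor of automorphy, and for $g\in \mathrm{SL}_2(\dbR)$ put
$$\phi(g)=j(g,i)^{-1}\vartheta(gi)^2\eta(\hgt(gi)/H).$$
Write $g=\gam g'$, where $\gam\in \mathrm{SL}_2(\dbZ)$ and $\mathrm{Im}\,g'i=\hgt(gi)$. In Iwasawa coordinates near $g'$, the function $\phi(\gam\,\cdot)$ is
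$$e^{i\theta}y^{1/2}(\vartheta^2|\gam)(x+iy)\eta(y/H).$$
Left-invariant differential operators are polynomials in $y\partial_x$, $y\partial_y$ and $\partial_\theta$, whose coefficients are trigonometric polynomials in $\theta$. Each fixed left-invariant derivative of $\phi$ is consequently $O(\hgt(gi)^{1/2})$, uniformly in $H$. In particular $\Theta_H'(\alp)\ll X^{3/2}H^{1/2}$. Hence $\sum l^2|\rho(l)|^2\ll X^3H$, which gives the second bound in (\ref{3.4}).\par

Finally, let $g_0=\left( \begin{smallmatrix}1&b/r\\0&1\end{smallmatrix}\right)$ and $N=4r^2$, and define $\Phi$ on $\dbH$ by
$$\Phi(gi)=\phi(g_0g)\overline{\phi(g)}.$$
Since $g_0\Gam_1(N)g_0^{-1}\subseteq \Gam_1(4)$, this function is $\Gam_1(N)$-invariant. Clearing denominators shows that $\hgt(z+b/r)\le r^2\hgt(z)$. As $\Delta$ is induced by the Casimir operator, Leibniz's rule yields $\Delta^k\Phi(z)\ll_k r\hgt(z)$. The sum in (\ref{3.5}) is equal to
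$$\int_0^1\Theta_H(\alp+b/r)\overline{\Theta_H(\alp)}e(h\alp)\d\alp =X\int_0^1\Phi(z_\alp)e(h\alp)\d\alp .$$
By Lemma \ref{lemma3.1}, this is $\ll r^c(X^{5/8}+H^{1/2}X^{1/2+\eps})$ for a suitable $c$. Since $H^{1/2}\le X^{1/6-\del}$, we obtain (\ref{3.5}).
\end{proof}

We now fix $\tau=\del/(c+4)$. By a {\it weight} we mean a non-negative function on $\dbZ$ of the form $\nu(m)=\sum_t\widehat\nu(t)e(tm)$, where $t$ runs over rationals in $[0,1)$ with denominator at most $X^\tau$, and $\sum_t|\widehat\nu(t)|\le X^\tau$. For such a function we put
$$\Omega(\nu)=\max_{0<|M|\le X^2}Y^{-2}\sum_{1\le y_1,y_2\le Y}\nu(M-y_1^6-y_2^6).$$
Let $\calZ$ be a set of $Z$ integers in $(X/2,X]$, with $1\le Z\le X^\tau$. Write $b_k$ for the number of triples $(n,y_1,y_2)$ with $n\in \calZ$, $1\le y_1,y_2\le Y$ and $n-y_1^6-y_2^6=k$. We say that $G$ {\it belongs to} $\calZ$ when
$$G(\alp)=\sum_k\bet_ke(-k\alp)\quad \text{with}\quad |\bet_k|\le e^{2\pi}b_k.$$

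\begin{lemma}\label{lemma3.3}
Let $\nu$ be a weight, suppose that $G$ belongs to $\calZ$, and put
$$B(m)=\int_0^1\Theta_H(\alp)G(\alp)e(m\alp)\d\alp .$$
Then
$$\sum_{m\in \dbZ}\nu(m)|B(m)|^2\ll XY^2Z\left( \Omega(\nu)\log H+X^{-\tau}\right) .$$
\end{lemma}

\begin{proof} One has $B(m)=\sum_k\bet_k\rho(k-m)$, so the sum in question is
$$\sum_{k,k'}\bet_k\overline{\bet_{k'}}\sum_l\nu(k-l)\rho(l)\overline{\rho(l+k'-k)}.$$
When $k\ne k'$, we insert the Fourier expansion of $\nu$ and apply (\ref{3.5}). These terms contribute
$$\ll (Y^2Z)^2X^{(c+1)\tau}X^{2/3-\del+\eps}\ll X^{1-\tau}Y^2Z.$$

\par Next, one has $b_k^2\le 2b_k+b_k'$, where $b_k'$ counts the pairs of triples representing $k$ that do not coincide up to the order of $y_1$ and $y_2$. The estimates for (\ref{2.8}) give $\sum_kb_k'\ll Z^2Y^{15/8}$. Since $\nu\le X^\tau$, it follows from (\ref{3.4}) that the terms with $k=k'$ contribute
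$$\ll X^{1+\tau}LZ^2Y^{15/8}+\sum_{n\in \calZ}\sum_l|\rho(l)|^2\sum_{1\le y_1,y_2\le Y}\nu(n-l-y_1^6-y_2^6).$$
The first term is $O(X^{1-\tau}Y^2Z)$. In the second, Lemma \ref{lemma3.2} shows that those $l$ with $l=n$ or $|n-l|>X^2$ contribute $O(X^{\tau+\eps}Y^2Z)$. The remaining $l$ contribute $O(XY^2Z\,\Omega(\nu)\log H)$.
\end{proof}

\section{Estimates for sums of two cubes} We next construct a weight adapted to sums of two cubes. The symbol $\dbE$ denotes the mean of a periodic function over a complete period. Let $\sigma_p(m)$ be $p^{-1}$ times the number of solutions of $x_1^3+x_2^3\equiv m\mmod{p}$. Put $\kap_p=\kap$ when $p\equiv 1\mmod{3}$, and $\kap_p=0$ otherwise.

\begin{lemma}\label{lemma4.1}
Let $p$ be large, and let $-2\le s\le 2$. Then $1\le \sigma_p(0)\le 3$, and $\sigma_p(m)=1+O(p^{-1/2})$ for $p\nmid m$. Also,
\begin{equation}\label{4.1}
\dbE\,\sigma_p^s=1+O(p^{-1}),\qquad \dbE\,\sigma_p^{1/2}=1-\kap_p/p+O(p^{-3/2}),
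\end{equation}
and for every integer $M$ one has
\begin{equation}\label{4.2}
\dbE_{y_1,y_2}\,\sigma_p(M-y_1^6-y_2^6)^s=\dbE\,\sigma_p^s+O(p^{-3/2}(p,M)^{1/2}).
\end{equation}
\end{lemma}

\begin{proof} If $p\equiv 2\mmod{3}$, then $\sigma_p$ is identically $1$. Suppose then that $p\equiv 1\mmod{3}$, and let $\chi$ be a cubic character modulo $p$. We use the standard evaluations of Jacobi sums \cite[Chapter 8]{IR1990}. One has $\sigma_p(0)=3-2/p$, while for $p\nmid m$,
$$p\sigma_p(m)=p-2+2\,\mathrm{Re}\left( J(\chi,\chi)\overline\chi(m)\right) ,\qquad |J(\chi,\chi)|=p^{1/2}.$$
Thus $\sum_{m=1}^{p-1}(\sigma_p(m)-1)^2=2+O(p^{-1/2})$. Since $\dbE\,\sigma_p=1$, the first part of (\ref{4.1}) follows by Taylor expansion. For the second, we have
$$\dbE\,\sigma_p^{1/2}=1-\tfrac12\dbE(\sigma_p^{1/2}-1)^2=1-\frac{(\sqrt3-1)^2+\frac12}{2p}+O(p^{-3/2}),$$
and the fraction here is $\kap/p$.\par

As $\sigma_p$ is constant on the cosets of the non-zero cubes, we may write
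$$\sigma_p(m)^s=c_0+c_1{\mathbf 1}_{p|m}+\mathrm{Re}(c_2\chi(m)),$$
with $c_1\ll 1$ and $c_2\ll p^{-1/2}$. Expansion in characters of order dividing $6$ leads to Jacobi sums in two and three variables, and gives
\begin{equation}\label{4.3}
\mathrm{card}\{y_1,y_2\mmod{p}:y_1^6+y_2^6\equiv M\}=p+O(p^{1/2}(p,M)^{1/2})
\end{equation}
and
$$\sum_{y_1,y_2=1}^p\chi(M-y_1^6-y_2^6)\ll p\,(p,M)^{1/2}.$$
These bounds establish (\ref{4.2}). We note that (\ref{4.3}) holds for all primes $p$.
\end{proof}

Let $C$ be a sufficiently large absolute constant, and put
$$D=L^{10},\qquad J=2\lceil (C+2)\log L\rceil ,\qquad U=X^{\tau/(4J)}.$$
Thus $\log U\asymp L/\log L$. Write $\exp_J(x)=\sum_{j=0}^Jx^j/j!$. The derivative of $\exp_J(x)\exp_J(-x)$ is $x^J(\exp_J(x)-\exp_J(-x))/J!$, and this has the sign of $x$, because $J$ is even. For all real $x$, therefore,
\begin{equation}\label{4.4}
\exp_J(x)\exp_J(-x)\ge 1\quad \text{and}\quad \exp_J(x)>0.
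\end{equation}

\begin{lemma}\label{lemma4.2}
For $D<p\le U$, let $\ell_p:\dbZ^2\rightarrow [-C,C]$ have period $p$ in each variable, and suppose that $\dbE\,e^{\pm 2\ell_p}\le 1+C/p$. Put $\ell=\sum_{D<p\le U}\ell_p$. Then for $T\ge Y$ one has
$$\sum_{1\le x_1,x_2\le T}\exp_J(\ell(x_1,x_2))\ll T^2\Bigl( \prod_{D<p\le U}\dbE\,e^{\ell_p}+L^{-2}\Bigr) .$$
\end{lemma}

\begin{proof} Expand $\exp_J(\ell)$ as a sum of terms $\ell_{p_1}\cdots \ell_{p_j}/j!$. Each has period at most $U^J$, and their suprema add up to $O(U^J)$. The sum in question is therefore $T^2\dbE\exp_J(\ell)+O(TU^{2J})$. Now
$$|\exp_J(x)-e^x|\le 2^{-J}(e^{2x}+e^{-2x}),$$
and by the Chinese Remainder Theorem one has $\dbE\,e^\ell=\prod \dbE\,e^{\ell_p}$ and $\dbE\,e^{\pm 2\ell}\ll L^C$. The lemma follows, since $2^{-J}\le L^{-C-2}$ and $U^{2J}\le X^\tau$.
\end{proof}

Define
$$\lambda(m)=\tfrac12\sum_{D<p\le U}\log \sigma_p(m)\quad \text{and}\quad \nu_0(m)=\exp_J(\lambda(m)).$$
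The moduli of the Fourier coefficients of $\lambda$ sum to at most $U^2$. Hence both $\nu_0$ and $\exp_J(-\lambda)$ are weights. For $D\le V\le U$, let $\calA(V)$ be the set of natural numbers $x\le P$ having no prime factor in $(D,V]$, and let $a_V(m)$ be the number of solutions of $m=x_1^3+x_2^3$ with $x_1,x_2\in \calA(V)$.

\begin{lemma}\label{lemma4.3}
One has $\Omega(\nu_0)\ll L^{\eps-\kap/2}$. Moreover, when $D\le V\le U$,
$$\sum_ma_V(m)^2\nu_0(m)^{-1}\ll P^2L^{\eps-\kap/2}(\log V)^{-1}.$$
\end{lemma}

\begin{proof} Let $0<|M|\le X^2$. By Lemma \ref{lemma4.1}, we may apply Lemma \ref{lemma4.2} with $\ell_p=\frac12\log \sigma_p(M-y_1^6-y_2^6)$. The $O(L)$ primes $p>D$ dividing $M$ affect the resulting product by only a bounded factor. Hence
$$\Omega(\nu_0)\ll \prod_{D<p\le U}(1-\kap_p/p)+L^{-2}\ll \Bigl( \frac{\log D}{\log U}\Bigr)^{\kap/2}\ll L^{\eps-\kap/2}.$$

\par For the second bound, (\ref{4.4}) gives $\nu_0^{-1}\le \exp_J(-\lambda)\le X^\tau$. By the paucity estimate for cubes, the sum in question is at most
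$$2\sum_{x_1,x_2\in \calA(V)}\exp_J(-\lambda(x_1^3+x_2^3))+O(X^\tau P^{15/8}).$$
This time we take
$$\ell_p(x_1,x_2)=-\tfrac12\log \sigma_p(x_1^3+x_2^3)-{\mathbf 1}_{p\le V}({\mathbf 1}_{p|x_1}+{\mathbf 1}_{p|x_2})\log 2.$$
The last summand equals $\exp_J(\ell(x_1,x_2))$, and by positivity we may then extend the sum to all $x_1,x_2\le P$. The mean of $\sigma_p(x_1^3+x_2^3)^s$ is $\dbE\,\sigma_p^{1+s}$. Also, when $p$ divides exactly one of $x_1$ and $x_2$, one has $\sigma_p(x_1^3+x_2^3)=1+O(p^{-1/2})$. It follows from (\ref{4.1}) that $\dbE\,e^{\pm 2\ell_p}=1+O(1/p)$ and
$$\dbE\,e^{\ell_p}=1-(\kap_p+{\mathbf 1}_{p\le V})/p+O(p^{-3/2}).$$
Lemma \ref{lemma4.2} now gives the stated bound.
\end{proof}

Write
$$f_3(\alp;V)=\sum_{x\in \calA(V)}e(x^3z_\alp).$$
Our last auxiliary estimate allows $f_3(\alp)$ to be replaced by this sifted sum on the set where $\hgt(z_\alp)\ge V^4$.

\begin{lemma}\label{lemma4.4}
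When $D\le V\le U$ and $Q^2V^4\le X$, one has
$$\int_{\grM(Q)}|f_3(\alp)-f_3(\alp;V)|^4\d\alp \ll P^2L^{-7}.$$
\end{lemma}

\begin{proof} Sort the integers $x\notin \calA(V)$ by their least prime factor in $(D,V]$. This gives
$$f_3(\alp)-f_3(\alp;V)=\sum_{D<p\le V}h_p(p^3\alp),\quad h_p(\gam)=\sum_{1\le x\le P/p}c_p(x)e(\gam x^3),$$
with $|c_p(x)|\le 1$. The paucity estimate shows that $\int_0^1|h_p(\gam)|^4\d\gam \ll (P/p)^2$. At most $L$ of the primes in the sum divide $q(\alp)$. By H\"older's inequality, their contribution to the fourth moment is
$$\ll L^3\sum_{p>D}(P/p)^2\ll P^2L^3D^{-1}.$$

\par Let $\grM_p$ be the set of $\alp\in \grM(Q)$ with $p\nmid q(\alp)$. We claim that $\alp\mapsto p^3\alp$ is injective on $\grM_p$, modulo $1$. Suppose that $\alp,\alp'\in \grM_p$ have approximations $a/q$ and $a'/q'$, and that $\alp-\alp'=b/p^3$ with $b\in \dbZ$. Then
$$\Bigl| \frac aq-\frac{a'}{q'}-\frac{b}{p^3}\Bigr| \le \frac{2Q^2}{qq'X}<\frac{1}{qq'p^3}.$$
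The left hand side must vanish, and since $p\nmid qq'$ we find that $p^3|b$. This confirms the claim. A change of variable now yields
$$\int_{\grM_p}|h_p(p^3\alp)|^4\d\alp \le p^{-3}\int_0^1|h_p(\gam)|^4\d\gam \ll P^2p^{-5}.$$
By Minkowski's inequality, the primes not dividing $q(\alp)$ therefore contribute
$$\ll P^2\Bigl( \sum_{p>D}p^{-5/4}\Bigr)^4\ll P^2D^{-1}.$$
The lemma follows on recalling that $D=L^{10}$.
\end{proof}

\section{The exceptional set} The results of \S\S3 and 4 combine to give the following minor arc estimate.

\begin{lemma}\label{lemma5.1}
When $G$ belongs to $\calZ$, one has
$$\int_0^1\Theta_{H^*}(\alp)f_3(\alp)^2G(\alp)\d\alp \ll XZ^{1/2}L^{\eps-\kap/2}.$$
\end{lemma}

\begin{proof} Suppose that $L^2\le H\le H^*$ and $D\le V\le U$, and let $B(m)$ be as in Lemma \ref{lemma3.3}. By Cauchy's inequality,
$$\Bigl| \int_0^1\Theta_H(\alp)f_3(\alp;V)^2G(\alp)\d\alp \Bigr|^2\le \Bigl( \sum_m\frac{a_V(m)^2}{\nu_0(m)}\Bigr) \Bigl( \sum_m\nu_0(m)|B(m)|^2\Bigr) .$$
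Since $P^2Y^2=X$, we deduce from Lemmata \ref{lemma3.3} and \ref{lemma4.3} that
\begin{equation}\label{5.1}
\int_0^1\Theta_H(\alp)f_3(\alp;V)^2G(\alp)\d\alp \ll XZ^{1/2}L^{\eps-\kap/2}\Bigl( \frac{\log H}{\log V}\Bigr)^{1/2}.
\end{equation}
The case $\nu=1$ of Lemma \ref{lemma3.3} also gives
\begin{equation}\label{5.2}
\int_0^1|\Theta_H(\alp)G(\alp)|^2\d\alp \ll XY^2ZL.
\end{equation}

\par Put $H_0=D^4$ and $H_{j+1}=\min\{H_j^2,H^*\}$, and let $I$ be least with $H_I=H^*$. Then $I\ll \log L$, and
$$\Theta_{H^*}=\Theta_{H_0}+\sum_{0\le j<I}\Psi_j,\quad \text{where}\quad \Psi_j=\Theta_{H_{j+1}}-\Theta_{H_j}.$$
As $f_3(\alp;D)=f_3(\alp)$, the term $\Theta_{H_0}$ is handled by (\ref{5.1}) with $V=D$.\par

For $0\le j<I$, put $V_j=\min\{H_j^{1/4},U\}$ and $Q_j=(X/H_j)^{1/2}$. The function $\Psi_j$ vanishes outside $\grM(Q_j)$, and $Q_j^2V_j^4\le X$. Both $f_3(\alp)$ and $f_3(\alp;V_j)$ have fourth moment $O(P^2)$. Hence H\"older's inequality, (\ref{5.2}) and Lemma \ref{lemma4.4} show that
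$$\int_0^1\left| \Psi_j(\alp)\left( f_3(\alp)^2-f_3(\alp;V_j)^2\right) G(\alp)\right| \d\alp \ll (XY^2ZL)^{1/2}PL^{-7/4},$$
which is $O(XZ^{1/2}L^{-1})$. Moreover, one has $\log H_{j+1}\ll (\log L)(\log V_j)$. Applying (\ref{5.1}) with $H=H_j$ and $H=H_{j+1}$, we therefore obtain
$$\int_0^1\Psi_j(\alp)f_3(\alp;V_j)^2G(\alp)\d\alp \ll XZ^{1/2}L^{\eps-\kap/2}.$$
It remains only to sum over $j$.
\end{proof}

We now prove Theorem \ref{theorem1.1}, and may suppose that $\psi(t)\ll t^{\tau/3}$. Let $\calZ$ be any set of $Z$ integers $n\in (X/2,X]$ satisfying (\ref{1.2}), with $1\le Z\le X^\tau$. Write $\varsigma_n$ for the sign of $R(n)-\grC\grS(n)n$, and put
$$G(\alp)=f_6(\alp)^2\sum_{n\in \calZ}\varsigma_ne(-nz_\alp).$$
Then $G$ belongs to $\calZ$, and by (\ref{2.7}) we may apply Lemma \ref{lemma2.1} with $F=f_3^2$. In combination with (\ref{2.1}) and (\ref{2.5}), this gives
$$4\sum_{n\in \calZ}|R(n)-\grC\grS(n)n|=\int_0^1\Theta_{H^*}(\alp)f_3(\alp)^2G(\alp)\d\alp +O(ZX^{1-\del}).$$
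From (\ref{1.2}) and Lemma \ref{lemma5.1} we infer that
$$ZX\psi(X)^{-1}\ll XZ^{1/2}L^{\eps-\kap/2}+ZX^{1-\del}.$$
The final term is of smaller order than the left hand side, and so $Z\ll \psi(X)^2L^{\eps-\kap}$. For large $X$ this rules out $Z=[X^\tau]$. We may therefore take $\calZ$ to consist of all the exceptional integers in $(X/2,X]$, if there are any, and (\ref{1.3}) follows.\par

Finally, let $\eps$ be small, and apply (\ref{1.3}) to the intervals $(x/2,x]$ with $x=2^{-j}X$ large. Such an interval contains $O(\psi(X)^2(\log x)^{\eps-\kap})$ exceptional integers. In particular, it contains none unless $\log x\ll \psi(X)^{2/(\kap-\eps)}$. On summing over $j$, we conclude that
$$E(X;\psi)\ll \psi(X)^2\left( \min\{L,\psi(X)^{2/(\kap-\eps)}\}\right)^{1-\kap+\eps}.$$
This gives (\ref{1.4}), and Theorem \ref{theorem1.1} is proved.

\section{Prime variables} In this section $n$ is large and $X=n$. Put
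$$g(\alp)=\sum_{p\le Y/2}(\log p)e(p^6z_\alp).$$
Harman \cite[Theorem 1]{Har1981} shows that, when $(a,q)=1$ and $|\alp-a/q|\le q^{-2}$,
$$\sum_{p\le T}(\log p)e(\alp p^6)\ll T^{1+\eps}(q^{-1}+T^{-1/2}+qT^{-6})^{1/1024}.$$
By (\ref{2.6}) and partial summation, therefore,
\begin{equation}\label{6.1}
g(\alp)\ll Y^{1+\eps}W^{-1/1024}\ll YX^{-\del}\quad (\alp\notin \grP).
\end{equation}
We evaluate the major arcs with the two cubes held fixed. This leaves us free to impose further conditions on the cubes afterwards.

\begin{lemma}\label{lemma6.1}
Suppose that $3X/4\le M\le X$, and that $M-2$ is congruent to $1$ or $2$ modulo $24$. Then
$$\mathrm{Re}\int_\grP \Theta(\alp)g(\alp)^2e(-Mz_\alp)\d\alp \gg Y^2L^{-1}.$$
\end{lemma}

\begin{proof} When $X/2\le m\le X$, Fourier inversion and an integration by parts give
$$\int_{-W/X}^{W/X}(-2iw)^{-1}e(-mw)\d\bet =\pi+O(W^{-1}).$$
By (\ref{2.3}) and (\ref{2.4}), the integral in the lemma is therefore
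\begin{equation}\label{6.2}
\pi \sum_{q\le W}\sum_{p_3,p_4\le Y/2}(\log p_3)(\log p_4)\gra_q(M-p_3^6-p_4^6)+O(Y^2X^\eps W^{-1}).
\end{equation}
Let $\grs_q$ be the mean of $\gra_q(M-b_1^6-b_2^6)$ over the reduced residues $b_1,b_2$ modulo $q$, and put
$$\Xi_q=\max_{(b,q)=1}\Bigl| \sum_{\substack{p\le Y/2\\ p\equiv b\mmod{q}}}\log p-\frac{Y}{2\varphi(q)}\Bigr| .$$
Trivially $\Xi_q\ll YL/\varphi(q)$. A congruence $b^6\equiv l\mmod{r}$ has at most $6^{\omega(r)}$ reduced solutions. Writing $d(q)$ for the divisor function, we thus see from (\ref{2.4}) that
$$\sum_{\substack{b_1,b_2=1\\ (b_1b_2,q)=1}}^q|\gra_q(M-b_1^6-b_2^6)|\ll \varphi(q)\sum_{r|q}6^{\omega(r)}\le \varphi(q)d(q)^3.$$
Hence the inner sum in (\ref{6.2}) is $\frac14Y^2\grs_q+O(YL(1+d(q)^3\Xi_q))$. Since $W=Y^{3/50}$, Cauchy's inequality and the Bombieri--Vinogradov theorem \cite[Chapter 28]{Dav2000} show that (\ref{6.2}) equals
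$$\tfrac14\pi Y^2\sum_{q\le W}\grs_q+O(Y^2L^{-2}).$$

\par The function $\grs_q$ is multiplicative. Put $\gam(2)=3$, $\gam(3)=2$, and $\gam(p)=1$ for $p\ge 5$. When $p\nmid a$ and $h>\gam(p)$, the sum of $e(ab^6/p^h)$ over reduced residues $b$ vanishes, and so $\grs_{p^h}=0$. For odd $p$ one has $\gra_p(m)=(-1)^{(p-1)/2}({\mathbf 1}_{p|m}-1/p)$, whence (\ref{4.3}) gives $\grs_p\ll p^{-3/2}(p,M)^{1/2}$. It follows that
$$\sum_{q>W}|\grs_q|\le W^{-1/4}\sum_{q=1}^\infty q^{1/4}|\grs_q|\ll X^\eps W^{-1/4}.$$
Consider the Euler factors of $\sum_q\grs_q$. For $p\ge 5$ one has $1+\grs_p\ge 1/p$. When $p$ is $2$ or $3$, every reduced residue satisfies $b^6\equiv 1\mmod{p^{\gam(p)}}$. The factor is then $p^{-\gam(p)}$ times the number of solutions of
$$u^2+v^2\equiv M-2\mmod{p^{\gam(p)}},$$
and this is positive by hypothesis. Our bound for $\grs_p$ now shows that $\sum_q\grs_q\gg (\log L)^{-O(1)}$, and the lemma follows.
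\end{proof}

Let $s=[10\log L]$, and let $\grq$ be a product of $s$ distinct primes $p\equiv 7\mmod{12}$ with $L<p\le 2L$. Then
\begin{equation}\label{6.3}
\grq\le \exp\left( (10+o(1))(\log L)^2\right) .
\end{equation}
By the theorem of Landau and Page \cite[Chapter 20]{Dav2000}, the primes up to $P/2$ are equidistributed in reduced classes, with error $O(P\exp(-c_1\sqrt L))$ for some $c_1>0$, for all moduli up to $\exp(\sqrt L)$ other than the multiples of one possible exceptional integer. That integer exceeds $24$ when $X$ is large, so it cannot divide $24\grq$ for each of two coprime choices of $\grq$. We may therefore choose $\grq$ so that $24\grq$ is not among the excluded moduli.\par

Every even class modulo $24$ is the sum of two reduced classes. Choose $r_1$ and $r_2$ coprime to $24$ so that $n-2-r_1-r_2$ is congruent to $1$ or $2$ modulo $24$. Let $\mathcal P$ be the set of pairs of primes $(p_1,p_2)$ with
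$$p_i\le P/2,\quad p_i\equiv r_i\mmod{24}\quad \text{and}\quad p_1^3+p_2^3\equiv 0\mmod{\grq},$$
and let $A$ be its cardinality. The last congruence has $3^s\varphi(\grq)$ solutions in reduced classes, and hence
\begin{equation}\label{6.4}
A\gg 3^s\grq^{-1}P^2L^{-2}\gg \grq^{-1}P^2L^8.
\end{equation}
Put
$$F(\alp)=\sum_{(p_1,p_2)\in \mathcal P}e((p_1^3+p_2^3)z_\alp)\quad \text{and}\quad G(\alp)=L^{-2}g(\alp)^2e(-nz_\alp).$$
Then $G$ belongs to $\calZ=\{n\}$. On detecting the congruence modulo $\grq$ by additive characters, and recalling (\ref{6.1}), we see that Lemma \ref{lemma2.1} applies with $Z=1$. Since $p_i^3\equiv r_i\mmod{24}$, we may also apply Lemma \ref{lemma6.1} with $M=n-p_1^3-p_2^3$ for each pair in $\mathcal P$. Thus
\begin{equation}\label{6.5}
\mathrm{Re}\int_\grP \Theta FG\d\alp \gg AY^2L^{-3}.
\end{equation}

\par For the minor arcs, let $\nu$ be the indicator function of the multiples of $\grq$. This is a weight. Each prime $p|\grq$ is congruent to $3$ modulo $4$, so $y_1^6+y_2^6\equiv 0\mmod{p}$ has only the trivial solution. Together with (\ref{4.3}), this shows that
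$$\Omega(\nu)\ll \grq^{-1}\prod_{p|\grq}(1+O(p^{-1/2}))\ll \grq^{-1}.$$
All the frequencies of $F$ are multiples of $\grq$, and
$$\int_0^1|F(\alp)|^2\d\alp \le 2A+O(P^{15/8})\ll A.$$
By Cauchy's inequality, Lemma \ref{lemma3.3} and (\ref{6.4}), therefore,
$$\int_0^1\Theta_{H^*}FG\d\alp \ll (AXY^2L\grq^{-1})^{1/2}=AY^2\Bigl( \frac{P^2L}{A\grq}\Bigr)^{1/2}\ll AY^2L^{-7/2}.$$
This is of smaller order than the right hand side of (\ref{6.5}), and so is the error $O(X^{1-\del})$ in Lemma \ref{lemma2.1}. We conclude that
$$\int_0^1\Theta FG\d\alp \gg AY^2L^{-3}\gg n\grq^{-1}.$$
The integral on the left counts solutions of $u^2+v^2+p_1^3+p_2^3+p_3^6+p_4^6=n$ with $u,v\in \dbZ$, each with a weight between $0$ and $1$. Only $O(n^{5/6+\eps})$ of them have $uv=0$. There are consequently $\gg n\grq^{-1}$ solutions with $u,v\in \dbN$, and Theorem \ref{theorem1.2} follows from (\ref{6.3}).

\begin{thebibliography}{99}

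\bibitem{BH2008} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. \textbf{144} (2008), 321--339.

\bibitem{Bru1988} J. Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 27--33.

\bibitem{BW2023} J. Br\"udern and T. D. Wooley, \emph{On Waring's problem for larger powers}, J. Reine Angew. Math. \textbf{805} (2023), 115--142; arXiv:2211.10380.

\bibitem{CKMS2023} C. Chen, B. Kerr, J. Maynard and I. E. Shparlinski, \emph{Metric theory of Weyl sums}, Math. Ann. \textbf{385} (2023), 309--355; arXiv:2011.09306.

\bibitem{Dav2000} H. Davenport, \emph{Multiplicative number theory}, 3rd edition, Springer, New York, 2000.

\bibitem{Dra2017} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method}, Proc. London Math. Soc. (3) \textbf{114} (2017), 684--732.

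\bibitem{Erd1936} P. Erd\H os, \emph{On the representation of an integer as the sum of $k$ $k$-th powers}, J. London Math. Soc. \textbf{11} (1936), 133--136.

\bibitem{Har1981} G. Harman, \emph{Trigonometric sums over primes I}, Mathematika \textbf{28} (1981), 249--254.

\bibitem{Hoo1981} C. Hooley, \emph{On Waring's problem for two squares and three cubes}, J. Reine Angew. Math. \textbf{328} (1981), 161--207.

\bibitem{IR1990} K. Ireland and M. Rosen, \emph{A classical introduction to modern number theory}, 2nd edition, Springer, New York, 1990.

\bibitem{Iwa2002} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd edition, Amer. Math. Soc., Providence, RI, 2002.

\bibitem{Kak1948} S. Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. (2) \textbf{49} (1948), 214--224.

\bibitem{Kim2003} H. H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with Appendix 1 by D. Ramakrishnan and Appendix 2 by H. H. Kim and P. Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

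\bibitem{LZ2021} J. Liu and L. Zhao, \emph{Representation by sums of unlike powers}, J. Reine Angew. Math. \textbf{781} (2021), 19--55.

\bibitem{LM2015} X. L\"u and Q. Mu, \emph{Exceptional sets in Waring's problem: two squares, two cubes and two sixth powers}, Taiwanese J. Math. \textbf{19} (2015), 1359--1368.

\bibitem{Mar2011} O. Marmon, \emph{Sums and differences of four $k$th powers}, Monatsh. Math. \textbf{164} (2011), 55--74.

\bibitem{RS2015} M. Radziwi\l\l\ and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015), 1029--1068.

\bibitem{SW1995} C. M. Skinner and T. D. Wooley, \emph{Sums of two $k$th powers}, J. Reine Angew. Math. \textbf{462} (1995), 57--68.

\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy-Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.

\bibitem{Woo2013} T. D. Wooley, \emph{On Waring's problem: some consequences of Golubeva's method}, J. London Math. Soc. (2) \textbf{88} (2013), 699--715.

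\bibitem{Woo2014} T. D. Wooley, \emph{On Waring's problem: two squares, two cubes and two sixth powers}, Quart. J. Math. \textbf{65} (2014), 305--317.

\end{thebibliography}
\end{document}
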